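\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\tb}{{\tt tb}}
\newcommand{\rot}{{\tt rot}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title{Loose Legendrian knots without a common overtwisted disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a closed $3$-manifold all but finitely many overtwisted
contact structures have a single contact isotopy class of overtwisted
discs. In these structures, loose Legendrian knots are classified by
their formal isotopy class. Exceptions occur on every lens space.
\end{abstract}

\maketitle

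\section{Introduction}
In \cite[Theorem~6]{dige09} Ding and Geiges, extending work of
Dymara~\cite{dyma04}, gave sufficient conditions for two loose Legendrian
knots to be Legendrian isotopic. Their homotopical conditions can be
replaced by the necessary one that the knots be formally isotopic, see
\cite{ciel13} and~\cite{cach20}. A geometric hypothesis remains: the two
knots must miss the same overtwisted disc. For rational homology spheres,
Cavallo~\cite{cava18} weakened this to a pair of disjoint discs. The work
of Vogel~\cite{voge18} shows that on $S^3$ the hypothesis is needed for
exactly one overtwisted structure. Fern\'andez~\cite{fern24} removed it,
and proved a full parametric $h$-principle, whenever the Euler class
violates Thurston's inequality on some surface. This never happens for a
torsion Euler class, so these results leave infinitely many structures
undecided on every closed $3$-manifold other than~$S^3$.

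Here we remove the hypothesis on every closed $3$-manifold, for all but
finitely many overtwisted contact structures. In these structures any two
overtwisted discs are contact isotopic (Theorem~\ref{thm:discs}).
Consequently, formally isotopic loose knots are Legendrian isotopic, and
loops of contact structures are classified by the underlying loops of
plane fields (Theorem~\ref{thm:loose}). We do not determine the exceptions.
Vogel's theorem suggests that they are the connected sums of his
exceptional sphere with tight structures, but this turns out to be false.
Every lens space has an exception, and some of these do not even have the
Euler class of a tight structure (Theorem~\ref{thm:lens}).

The proof is an induction on the twisting of a Legendrian $1$-skeleton.
Colin, Giroux and Honda~\cite{cgh09} used such skeleta to show that tight
structures lie in finitely many homotopy classes. We need a version of
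their argument in which only the cells are tight and the skeleton may
admit a bounded number of destabilisations. Outside finitely many
homotopy classes, it supplies enough destabilisations for any two of
them to be compared by way of others.

Throughout, $M$ is a closed, connected, oriented $3$-manifold. Contact
structures are positive and cooriented, and contactomorphisms preserve the
coorientation. We freely use convex surface theory as in \cite{giro91},
\cite{hond00} and~\cite{geig08}. We also use Eliashberg's theorem that a
tight structure on a ball is determined, up to isotopy rel boundary, by the
characteristic foliation of the boundary~\cite{elia92}.

\section{Equivalence of overtwisted discs}
By an {\em overtwisted disc\/} we mean the germ of a contact embedding
of $(\R^3,\ker(\cos r\,dz+r\sin r\,d\varphi))$ along
$\{z=0,\ r\leq\pi\}$. Every overtwisted contact manifold contains one.
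Translation in $z$ gives disjoint parallel copies arbitrarily close to it.
We call two overtwisted discs {\em equivalent\/} if they are the ends of a
finite chain of overtwisted discs in which consecutive members are disjoint.
A parallel copy of $\Delta$ misses all discs close to $\Delta$, so contact
isotopic discs are equivalent.

Fix a contact structure $\xi$ on $M$. Write $\CC$ and $\PP$ for the spaces of
contact structures and of cooriented plane fields on $M$, and $\CC(A)$,
$\PP(A)$ for the subspaces of those that equal $\xi$ near~$A$. If $A$ is a
non-empty disjoint union of overtwisted discs, then $\CC(A)\to\PP(A)$ is a
weak homotopy equivalence by Eliashberg's theorem~\cite{elia89}. The
following consequence is familiar, cf.\ \cite{voge18,fern24}.

\begin{prop}
\label{prop:equiv}
Let $\Delta_0,\Delta_1$ be overtwisted discs, both disjoint from an
overtwisted disc~$\Delta'$. Any path of germs of smooth embeddings from
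$\Delta_0$ to $\Delta_1$ is homotopic, rel ends, to a path induced by a
contact isotopy. In particular, equivalent discs are contact isotopic.
\end{prop}

\begin{proof}
By shrinking the discs we may assume that the path misses $\Delta'$. Extend it
to an isotopy $\phi_t$ supported away from~$\Delta'$. The path
$\phi_t^*\xi$ in $\CC(\Delta')$ has both ends in
$\CC(\Delta_0\cup\Delta')$. The space of germs of plane fields along
$\Delta_0$ is homotopy equivalent to $S^2$, hence simply connected. So the
path is homotopic rel ends, in $\PP(\Delta')$, to one in
$\PP(\Delta_0\cup\Delta')$. By Eliashberg's theorem the same holds with $\CC$
in place of~$\PP$.

Gray stability writes the new path as $\psi_t^*\xi$, with
$\psi_t=\mathrm{id}$ near~$\Delta_0$. Since $\phi\mapsto\phi^*\xi$ is a
fibration, the path $\phi_t$ is homotopic rel ends to $\psi_t$ followed by
a path $\chi_t$ from $\psi_1$ to $\phi_1$ with $\chi_t^*\xi=\psi_1^*\xi$.
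The required contact isotopy is $\chi_t\circ\psi_1^{-1}$.

For the last assertion, two disjoint discs both miss a parallel copy of one
of them.
\end{proof}

The idea of the next proposition is that of the strongly overtwisted
surfaces in~\cite{fern24}.

\begin{prop}
\label{prop:kappa}
In a contact $3$-sphere, an oriented Legendrian unknot $L$ with
$\tb(L)-\rot(L)\geq 1$ determines an equivalence class $\kappa(L)$ of
overtwisted discs. This class is invariant under Legendrian isotopy and
natural under contactomorphisms. If $L$ is the boundary of an overtwisted
disc $\Delta$, oriented so that $\rot(L)=-1$, then $\kappa(L)$ is the class
of~$\Delta$.
\end{prop}

\begin{proof}
Let $D$ be a disc bounded by the positive transverse push-off of $L$, whose
self-linking number is $\tb(L)-\rot(L)$. By the Bennequin--Eliashberg
inequality~\cite{elia92}, every neighbourhood of $D$ is overtwisted. The same
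is true of a nearby parallel copy $D'$ of~$D$. All overtwisted discs close to
$D$ miss one close to $D'$, so they are equivalent. Their class is unchanged
by small perturbations of $D$ and its boundary. Any two discs spanning an
unknot in $S^3$ are isotopic, so the class depends only on the Legendrian
isotopy class of~$L$. For $L=\partial\Delta$, take $D$ so close to $\Delta$
that it misses a parallel copy of~$\Delta$.
\end{proof}

Let $\xi_{-1}$ be the overtwisted structure on $S^3$ that is homotopic, as a
plane field, to the negative tight structure. We use the following results of
Vogel~\cite{voge18}.
\begin{itemize}
\item[(V1)] In any other overtwisted structure on $S^3$, Legendrian unknots with
the same $\tb$ and $\rot$ are Legendrian isotopic.
\item[(V2)] In $\xi_{-1}$ there are loose unknots with the same $\tb$ and $\rot$
that are not Legendrian isotopic. A non-loose unknot with $\tb=1$ is unique
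up to Legendrian isotopy and orientation.
\end{itemize}

\begin{prop}
\label{prop:ball}
Suppose that $(M,\xi)$ is not the connected sum of a tight contact manifold with
$(S^3,\xi_{-1})$. Then two overtwisted discs that lie in a common embedded
ball are equivalent.
\end{prop}

\begin{proof}
Choose a ball $B$ with convex boundary that contains both discs in its interior.
If $M\setminus B$ is overtwisted, we are done. Otherwise $\partial B$ has
connected dividing set. Capping off both sides with Darboux balls then gives
$(M,\xi)=(M,\eta)\#(S^3,\xi')$, where $\eta$ is tight, and so
$\xi'\neq\xi_{-1}$. By (V1) and Proposition~\ref{prop:kappa}, the two discs are
joined by a chain in $(S^3,\xi')$.

This chain misses some interior point of the cap. A contact isotopy supported
near the cap shrinks the cap into a small neighbourhood of that
point~\cite{coli97}. Its inverse moves the chain into $B$ and fixes the two
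given discs.
\end{proof}

\section{Legendrian skeleta}
Fix a smooth simplicial triangulation of $M$. Let $N$ be a regular
neighbourhood of the $1$-skeleton, made up of a ball around each vertex and a
handle $N_e=D^2\times[0,1]$ for each edge~$e$. Let $H$ be the closure of
$M\setminus N$. The $2$-simplices meet $H$ in discs whose boundaries run over
the handles along lines $\{p\}\times[0,1]$. These discs cut $H$ into balls.

Choose a contact structure on $N$ that makes it a standard neighbourhood of a
Legendrian copy of the $1$-skeleton, its {\em spine}. After reparametrising the
handles and applying Legendrian realisation on the convex surface $\partial N$,
we may assume that the boundaries of the discs are Legendrian. We may also assume
that on each handle the spine is $\{0\}\times[0,1]$ and the structure is
\begin{equation}
\label{eqn:model}
\cos\theta(t)\,dx-\sin\theta(t)\,dy=0,\qquad\theta'>0,
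\end{equation}
with $\theta$ making one full turn. We call the $t$-direction {\em vertical}.
For a tuple $n=(n_e)$ of positive integers, let $\zeta_n$ be the structure on $N$
in which $\theta$ makes $n_e$ full turns in~$N_e$.

A {\em skeleton\/} of $(M,\xi)$ is a contact embedding $(N,\zeta_n)\to(M,\xi)$
that is smoothly isotopic to the inclusion. We denote it by the image $\Lambda$
of the spine, identify $N$ with its image, and put $|\Lambda|=\sum n_e$. The
neighbourhood $N$ can be shrunk as close to $\Lambda$ as we please. If the edges
of $\Lambda$ are replaced by other Legendrian arcs, smoothly isotopic to them rel
a neighbourhood of the vertices, the result is again a skeleton as long as the new
twisting numbers $n_e$ are positive. Stabilising $e$ raises $n_e$ by one.

\begin{prop}
\label{prop:common}
Any two overtwisted discs $\Delta_0,\Delta_1$ are contact isotopic to discs in the
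complement of one skeleton.
\end{prop}

\begin{proof}
Embed neighbourhoods of the vertices in Darboux balls that miss
$\Delta_0\cup\Delta_1$. For $i=0,1$, push the edges smoothly off $\Delta_i$,
approximate them by Legendrian arcs, and stabilise. This gives skeleta
$\Lambda_i\subset M\setminus\Delta_i$ that are smoothly isotopic rel a
neighbourhood of the vertices.

Smoothly isotopic Legendrian curves become Legendrian isotopic after
stabilisation, by Fuchs and Tabachnikov~\cite[Theorem~4.4]{futa97}. Their proof is
local. It applies to arcs with fixed ends in any contact manifold, once the
isotopy is broken into steps supported in Darboux balls. So after further small
stabilisations, a contact isotopy carries $\Lambda_1$ to~$\Lambda_0$.
\end{proof}

A {\em cutting\/} of a skeleton is a system of disjoint convex discs in $H$, with
standard collars, that is isotopic rel boundary to the system above. We call
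these discs {\em faces}. Removing a thin invariant neighbourhood of each face from
$H$ and rounding corners leaves a union of balls with convex boundary, the
{\em cells}. The two sides of a face belong to different cells.

By isotopy discretisation \cite{coli97}, \cite[Section~3]{hond02}, cf.\
\cite{huan13}, any two cuttings of the same $H$ are related by a finite sequence
of {\em bypass moves}. Such a move changes one face by a bypass attachment. We
regard an isotopy through convex discs as a move with an empty bypass.

\section{Bypasses in a tight cell}
Let $T$ be a tight ball with convex boundary, so that its dividing set $\Gamma$
is connected. Let $a\subset\partial T$ be a Legendrian arc that meets $\Gamma$ in
its ends and in one interior point. A bypass can be attached abstractly along $a$
from the inside or from the outside. One of these attachments leaves $\Gamma$
connected, and the other produces three components.

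Orient $\Gamma$ as the boundary of the positive region, and orient $a$ so that its
first half lies in that region. Outside a neighbourhood of $a$ there are just two
possibilities for $\Gamma$, corresponding to the two cyclic orders of the points
$a\cap\Gamma$ on~$\Gamma$. Passing from one to the other exchanges the roles of the
two attachments.

An attachment that leaves $\Gamma$ connected is trivial: such a bypass exists in
any collar on that side, and its layer is isotopic to an invariant
one~\cite[Section~2]{hond02}. An attachment that disconnects $\Gamma$ is
overtwisted. Hence
\begin{equation}
\label{eqn:live}
\begin{array}{c}
\text{$T$ contains a bypass along $a$}\\
\Longleftrightarrow\ \text{attaching a bypass to $T$ along $a$ from outside
gives an overtwisted ball.}
\end{array}
\end{equation}
In this case we call $a$ {\em live}, and otherwise {\em dead}.

Now let $T$ be a tight cell. For each of its six edges $e$, the sphere
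$\partial T$ contains a vertical strip of $\partial N_e$. Write $e_T$ for the middle
line of the strip. It is Legendrian, and we call its $2n_e$ intersections with
$\Gamma$ {\em crossings}. A {\em position\/} is a subarc of $e_T$ spanned by three
consecutive crossings, none of which is among the first two or the last two. Let
$\nu(T,e)$ be the number of live positions on~$e_T$.

Successive positions start in regions of opposite sign. They are therefore both
dead or both live precisely when their triples of crossings, read along $e_T$,
have opposite cyclic orders on~$\Gamma$.

\begin{prop}
\label{prop:coil}
{\rm (a)} Let $x_1,\dots,x_m$ be consecutive crossings on $e_T$ such that any three
successive ones span a dead position. Then, up to reversal, they lie on $\Gamma$ in
the order
\[ x_1,x_3,x_5,\dots,x_6,x_4,x_2.\]
In particular, the arcs $I_i\subset\Gamma$ that join $x_i$ to $x_{i+2}$ and avoid
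$x_{i+1}$ have disjoint interiors, and these interiors contain no~$x_j$.

{\rm (b)} Let $T'\subset T$ be tight balls that differ by a bypass attached along
an arc disjoint from~$e_T$. Then
$\nu(T',e)\leq\nu(T,e)\leq 4\nu(T',e)+3$.
\end{prop}

\begin{proof}
(a) Suppose that $x_1,\dots,x_k$, $k\geq 3$, are ordered as claimed. Then $x_k$
lies between $x_{k-2}$ and $x_{k-1}$. The subarcs $x_{k-2}x_{k-1}$ and $x_kx_{k+1}$
of $e_T$ are disjoint and lie on the same side of $\Gamma$. So $x_{k+1}$ also lies
between $x_{k-2}$ and $x_{k-1}$. If it lay between $x_{k-2}$ and $x_k$, the triples
$(x_{k-2},x_{k-1},x_k)$ and $(x_{k-1},x_k,x_{k+1})$ would have the same cyclic
order. Hence it lies between $x_k$ and~$x_{k-1}$.

(b) A bypass in $T'$ is a bypass in $T$, which gives the first inequality. The
dividing curve of $T$ arises from that of $T'$ by cutting at three points and
joining the three oriented arcs in a different order. A position can change its
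type only if its crossings lie on three different arcs.

The dead positions of $T'$ form at most $\nu(T',e)+1$ blocks of successive
positions. In each block, a position $(x_i,x_{i+1},x_{i+2})$ can change its type
only if $I_i$ contains one of the three cut points. By (a), this happens at most
three times per block.
\end{proof}

A bypass $D\subset T$ at a position on $e_T$ destabilises the edge $e$, as
follows. In the model~\eqref{eqn:model}, the condition for $t\mapsto(p(t),t)$ to be
Legendrian is linear in $p$, and $p$ can travel from the centre of $D^2$ to any
given boundary point during one turn of~$\theta$. So we can slide $e$ inside $N_e$
onto the attaching arc of $D$, using one further turn at either end. Pushing $e$
across $D$ then gives a Legendrian graph $\Lambda_D$ of which $\Lambda$ is a
stabilisation, up to Legendrian isotopy~\cite{etho01}. For $n_e\geq 2$ this is a
skeleton, with $|\Lambda_D|=|\Lambda|-1$. It lies in the union of $N$ and an
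arbitrarily small neighbourhood of~$D$.

\begin{prop}
\label{prop:same-edge}
Let $D,D'$ be bypasses in a tight cell $T$ at positions on the same line $e_T$,
and let $n_e\geq 3$. Then $\Lambda_D$ and $\Lambda_{D'}$ are either Legendrian
isotopic, or Legendrian isotopic to stabilisations of a common skeleton.
\end{prop}

\begin{proof}
Slide $e$ onto all of $e_T$, except near the ends. A thin neighbourhood $B$ of $T$
is then a tight ball that meets $\Lambda$ in one unknotted arc, and both
destabilisations take place in~$B$. Perturb $\partial B$ so that it is convex and
the ends of the arc lie on its dividing curve. Giroux flexibility and
Eliashberg's uniqueness theorem identify $B$ with a round ball in
$(\R^3,\ker(dz+x\,dy))$, in such a way that the arc agrees with the $y$-axis near
its ends. The contact dilations $(sx,sy,s^2z)$ compress any isotopy of long knots
into this ball.

Topologically trivial long Legendrian knots are classified by $\tb$ and $\rot$, and
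all of them are stabilisations of the $y$-axis; this is the version of the theorem
of Eliashberg and Fraser~\cite{elfr09} proved in \cite[Proposition~3]{dige09}. Our
two destabilised arcs have the same $\tb$, and their rotation numbers differ by $0$
or~$2$. In the first case they are isotopic. In the second case they have the form
$S_+^{i+1}S_-^j$ and $S_+^iS_-^{j+1}$, so both are stabilisations of $S_+^iS_-^j$.
\end{proof}

\section{Cells with few bypasses}
This section contains the finiteness statement on which the induction rests. Its
proof follows the plan of~\cite{cgh09}, where the twisting is collected in prisms
and changed by Lutz modifications. In that paper $\xi$ is tight and the
triangulation is minimal. We assume neither, so we give the argument in full.

\begin{prop}
\label{prop:finite}
For every $k$ there is a finite set $\FF_k$ of homotopy classes of plane fields on
$M$ with the following property. If $(M,\xi)$ has a skeleton and a cutting such
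that all cells are tight and $\nu(T,e)\leq k$ for all $T$ and $e$, then the class
of $\xi$ belongs to~$\FF_k$.
\end{prop}

\begin{proof}
`Bounded' will mean bounded in terms of $k$ and the triangulation. After an isotopy
of $\xi$ we may assume that $N$ and the faces are the standard ones.

(i) {\em Normal form.} Since the cells are tight, the faces carry no closed
dividing curves. The boundary of a face has three vertical sides, and only a bounded
number of dividing arcs end elsewhere. Group the remaining arcs into {\em bands},
that is, maximal families of arcs that are parallel through arcs ending on the
vertical sides. Let $w_b$ be the number of arcs in the band~$b$. The {\em pattern\/}
of $\xi$ is the isotopy class of the dividing sets on the faces, with each band
replaced by a single arc. The pattern and the weights $w_b$ determine $n$ and the
dividing sets. By flexibility and uniqueness on the cells, they determine $\xi$ up
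to isotopy.

By flexibility, we may assume that each band lies in a rectangle ruled by Legendrian
segments that cross all its arcs. The thickened rectangle is a {\em box}, by which
we mean a product of a disc and an interval whose intervals are Legendrian. We call
these intervals vertical as well. Each handle $N_e$, together with the adjacent
collars of the thickened faces and the rounding, is also a box. The boxes of the
bands are attached to those of the edges along vertical walls, matching the vertical
lines.

The boxes meet the boundary of a cell $T$ in a vertically ruled subsurface. On it,
the angle $\psi$ between $\xi$ and $\partial T$ is strictly monotone along the
rulings, and the dividing curve $\Gamma$ may be taken to be
$\{\psi\in\pi/2+\pi\Z\}$.

(ii) {\em Spirals.} Fix a cell $T$, and let $X$ be the union of its six lines~$e_T$.
The crossings cut $\Gamma$ into {\em segments}. All but a bounded number of them are
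{\em ordinary}: they cross a single face, along one arc of a band. The others contain
a bounded number of arcs of bands. Mark the ends of the non-ordinary segments, the
crossings of live positions, and the first three and last three crossings of each
line. The number of marks is bounded. The unmarked crossings thus form a bounded
number of {\em runs\/} of consecutive crossings, and
Proposition~\ref{prop:coil}(a) applies to each run.

Given a run $x_1,\dots,x_m$, let $Q_i$ be the disc, on one side of $\Gamma$, that is
bounded by $I_i$, $I_{i+1}$ and the subarcs $x_ix_{i+1}$, $x_{i+2}x_{i+3}$ of~$X$.
Suppose that $I_i$ and $I_{i+1}$ contain no marks. Then no line ends in~$Q_i$.
Moreover, no arc of $X\cap Q_i$ has both ends on $I_i$, or both on $I_{i+1}$. Indeed,
the ends of an innermost such arc would be adjacent on~$\Gamma$. The two positions
containing this arc would then have the same cyclic order, so one of them would be
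live.

It follows that $X$ cuts $Q_i$ into rectangles, each lying between two ordinary
segments that follow adjacent arcs of a band. So $Q_i$ is vertically ruled, and $I_i$
and $I_{i+1}$ traverse the same sequence of bands.

A {\em spiral\/} is a union of at least four successive discs $Q_i$ of this kind. It
is an annulus, in which $\Gamma$ forms two helices. Choose a core circle of the spiral
that is transverse to the rulings and along which $\psi$ is strictly monotone. It meets
$\Gamma$ twice, and it traverses each band $b$ as often as $I_i$ does, say $c(b)$
times.

Every strand of $X$ that enters a spiral runs all the way through it, and its crossings
there belong to a single run. Different strands belong to different runs. To see this,
let $I_h$ be an arc of the spiral such that $I_{h\pm2}$ also belong to it, and let a
strand meet $I_{h-2}$, $I_h$, $I_{h+2}$ in $y^-$, $y$, $y^+$. The arc of the helix from
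$y^-$ to $y^+$ covers $I_h$. By Proposition~\ref{prop:coil}(a), its interior contains no
point of that run other than~$y$. Hence the number of strands, and with it the vector
$c$, is bounded.

We now select spirals by going through the runs one at a time. For the current run,
discard every index $i$ for which $I_i$ contains a mark or meets a spiral selected
earlier. Only a bounded number of the $I_i$ contain a mark or an end of an earlier helix.
The crossings of the run that lie in a given earlier spiral are consecutive. So the
remaining indices form a bounded number of blocks. Select the spiral defined by each block
of length at least five.

In the end we have a bounded number of spirals with disjoint interiors, and they contain
all but a bounded number of the segments. If $c_{T,j}$ are the vectors of their cores,
then for every band $b$ in a face of $T$ we have
\begin{equation}
\label{eqn:weights}
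w_b=r_T(b)+2\sum_j m_{T,j}\,c_{T,j}(b),
\end{equation}
with integers $m_{T,j}\geq 0$ and a bounded vector~$r_T$. It also follows that the number
of bands is bounded. So there are only finitely many patterns.

(iii) {\em Cylinders.} We claim that thin annuli around the selected cores are the vertical
boundaries of disjoint cylinders $D^2\times[0,1]\subset T$ on which $\xi$ has the
form~\eqref{eqn:model}. We also claim that $T$ remains tight when further full turns of
$\theta$ are inserted in these cylinders.

Consider the tight structure~\eqref{eqn:model} on $\R^3$ with $\theta(t)=t$. Cap off a long
piece of $D^2\times\R$ to obtain a ball $T_0$ with convex boundary. On its vertical boundary
the dividing set consists of two helices. The positions on the vertical lines of
$\partial T_0$ are dead. Otherwise a bypass would descend to a quotient $3$-torus and
destabilise a vertical circle, whereas these circles have maximal twisting~\cite{kand97}.

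Reversing the handedness of a pair of helices reverses the cyclic order of three consecutive
crossings, and so exchanges dead and live. The positions in a spiral are dead. Therefore each
spiral has the same handedness as the helices on~$\partial T_0$. Using $\psi$ and its
restriction to the core as coordinates, we can now identify a thin annulus around the core,
with its characteristic foliation, with a horizontal annulus on~$\partial T_0$.

Legendrian realise two curves parallel to each core, one on either side of its annulus. Cut $T$
along disjoint convex discs bounded by these curves. Each disc has a single dividing arc. Every
annulus now lies on the boundary of a tight ball of its own, and each of the two complementary
discs of that boundary contains one dividing arc. Flexibility and uniqueness identify this ball
with $T_0$, extending the identification of the annuli. This gives the cylinder. Inserting full
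turns merely lengthens $T_0$ inside $\R^3$, so the ball stays tight. Gluing along discs with a
single dividing arc preserves tightness~\cite{coli97,hond02}. This proves both claims.

(iv) {\em Comparison of two structures.} Suppose the proposition is false. Take an infinite
sequence of pairwise non-homotopic structures that satisfy the hypothesis. After passing to a
subsequence, we may assume that they have the same pattern, the same vectors $r_T$ and $c_{T,j}$,
and the same parities of the $m_{T,j}$. We may also assume that each $m_{T,j}$ is non-decreasing
along the sequence. Let $\xi,\xi'$ be its first two members, and put
$a_{T,j}=(m'_{T,j}-m_{T,j})/2\geq 0$. By~\eqref{eqn:weights},
\[ u_b:=\frac{w_b'-w_b}{4}=\sum_j a_{T,j}\,c_{T,j}(b)\]
for both cells $T$ adjacent to the band~$b$.

We build a closed surface $F$ in $(M,\xi)$ that is transverse to the vertical lines. In the $j$th
cylinder of $T$ take $a_{T,j}$ horizontal discs. On each of the two sides of the box of a band $b$,
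the boundaries of these discs give $u_b$ disjoint graphs over a side of the base. Extend them to
$u_b$ disjoint graphs over the whole base; this is possible because ordered tuples of heights form
a convex set. We then have a family of disjoint graphs over the entire boundary of the base of each
edge box. Extend these in the same way, keeping them horizontal near~$N_e$. This defines~$F$.

Let $\widetilde F$ be the boundary of a thin neighbourhood of~$F$. It is two-sided, so it has a
collar $\widetilde F\times[0,1]$ with vertical fibres and fibre coordinate~$t$. Define a contact
structure $\xi''$ by giving the contact planes one more full turn along these fibres.

The plane fields $\xi=\ker\alpha$ and $\xi''=\ker\alpha''$ are homotopic. Indeed, both forms vanish
on~$\partial_t$. Let $h\geq 0$ be supported in the collar and positive wherever the forms differ.
Then linear interpolation through the forms
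\[ \alpha,\quad\alpha+h\,dt,\quad\alpha''+h\,dt,\quad\alpha''\]
never produces a zero.

On the other hand, $\xi''$ is isotopic to~$\xi'$. To see this, consider a convex surface with
invariant contact form $\beta+u\,ds$, and suppose it is vertically ruled where it meets the collar.
In local coordinates $(\sigma,t)$ we have $\beta=g\,d\sigma$, and the contact condition says that
$(u,g)$ turns monotonically with~$t$. The modification adds a full turn to this pair. So the surface
stays convex, and each ruling gains two points of the dividing set at each passage
through~$\widetilde F$.

This applies to $\partial N$, to the faces, and to the rounded spheres that exhaust the region
between a cell and the surrounding faces. Hence $N$ and the faces are again a skeleton and a cutting
for~$\xi''$. Its cells are tight by~(iii). The pattern is unchanged, and since $2u_b$ sheets of
$\widetilde F$ pass through the box of $b$, the weights are $w_b+4u_b=w'_b$. By~(i), $\xi''$ is
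isotopic to~$\xi'$. Thus $\xi$ and $\xi'$ are homotopic, a contradiction.
\end{proof}

\section{Isotopy of overtwisted discs}
Let $\EE(M)$ be the union of $\FF_{79}$ and the set of homotopy classes of the structures
$\eta\#\xi_{-1}$, where $\eta$ is a tight structure on~$M$. Tight structures lie in finitely many
homotopy classes~\cite{cgh09}, so $\EE(M)$ is finite. By~\cite{elia89}, it accounts for only
finitely many isotopy classes of overtwisted structures.

\begin{thm}
\label{thm:discs}
Let $\xi$ be an overtwisted contact structure on $M$ whose homotopy class does not belong to the
finite set~$\EE(M)$. Then any two overtwisted discs in $(M,\xi)$ are contact isotopic.
\end{thm}

\begin{proof}
For a skeleton $\Lambda$, let $G(\Lambda)$ be the set of equivalence classes that are represented by
overtwisted discs in $M\setminus\Lambda$. By Propositions \ref{prop:equiv} and~\ref{prop:common}, it
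suffices to show that $G(\Lambda)$ always has exactly one element. We use induction on $|\Lambda|$,
and assume this for all skeleta smaller than~$\Lambda$.

The set $G(\Lambda)$ is invariant under Legendrian isotopy. A stabilisation can be made arbitrarily
small, so $G(\Lambda')\subset G(\Lambda'')$ whenever $\Lambda''$ is a stabilisation of~$\Lambda'$. In
particular, two skeleta smaller than $\Lambda$ that have a common destabilisation determine the same
class.

(i) We attach to each cutting of $\Lambda$ an element of $G(\Lambda)$, its {\em label}.

If some cell is overtwisted, the label is the class of any overtwisted disc in a cell. Discs in
different cells are disjoint, and discs in the same cell are equivalent by
Proposition~\ref{prop:ball}. So this is well defined.

Suppose all cells are tight. Call a pair $(T,e)$ {\em rich\/} if $\nu(T,e)\geq 20$; this implies
$n_e\geq 10$. By Proposition~\ref{prop:finite}, there is even a pair with $\nu(T,e)\geq 80$. Choose a
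rich pair $(T,e)$ and a bypass $D\subset T$ at a position on~$e_T$. The label is the unique element of
$G(\Lambda_D)$. By Proposition~\ref{prop:same-edge}, it does not depend on the choice of $D$ for the
given pair.

Let $(T',e')$ be another rich pair, and $D'$ a bypass for it. We choose $D$ so that the two
destabilisations can be performed together.
\begin{itemize}
\item If $T\neq T'$, the bypasses are automatically disjoint. If in addition $e=e'$, the stretch of $e$
used for $D'$ overlaps the stretches used for at most $13$ positions on~$e_T$. Choose $D$ at another live
position.
\item If $T=T'$, then $e\neq e'$. Remove a neighbourhood of $D'$ from~$T$. By
Proposition~\ref{prop:coil}(b), the smaller ball still has a live position on~$e_T$. Choose $D$ in this
ball.
\end{itemize}
In both cases $\Lambda_D$ and $\Lambda_{D'}$ have a common destabilisation. So the label is well defined.

(ii) We show that a bypass move does not change the label. Let $S$ be the bypass layer between the old and
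the new face. The two cells affected by the move are $T_1\cup S$ and $T_2$ in the first cutting, and $T_1$
and $S\cup T_2$ in the second.

Suppose that both cuttings have an overtwisted cell. Then overtwisted discs representing the two labels can
be chosen either disjoint or both inside the ball $T_1\cup S\cup T_2$. The labels agree by
Proposition~\ref{prop:ball}.

By symmetry, we may now assume that all cells of the first cutting are tight. Choose a pair $(T,e)$ in it with
$\nu(T,e)\geq 80$. Put $T^-=T_1$ if $T=T_1\cup S$, and $T^-=T$ otherwise. Then $T^-$ is contained in a cell of
each cutting, and $\nu(T^-,e)\geq 20$ by Proposition~\ref{prop:coil}(b). If all cells of the second cutting are
tight as well, then $e$ is rich in both of these cells. A bypass in $T^-$ then computes both labels.

In the remaining case the second cutting has an overtwisted cell, which must be $S\cup T_2$. It is enough to find
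a bypass $D\subset T$ at a position on $e_T$ and an overtwisted disc in $S\cup T_2$ that misses~$D$. For this disc
then represents the second label, and its class lies in $G(\Lambda_D)$.

If $T\neq T_2$, any bypass in $T^-$ will do. So let $T=T_2$, and let $a\subset\partial T_2$ be the arc along which
$S$ is attached. By~\eqref{eqn:live}, there is a bypass $D_a\subset T_2$ along~$a$. The arc $a$ lies in a face, so
it misses~$e_T$. By Proposition~\ref{prop:coil}(b), there is a bypass $D\subset T_2$ at a position on $e_T$ that is
disjoint from~$D_a$. Let $T_2'$ be the ball obtained by removing a thin neighbourhood of $D$ from~$T_2$. It still
contains~$D_a$. So $S\cup T_2'$ is overtwisted, by~\eqref{eqn:live} again, and it contains the required disc.

(iii) The existence of a label shows that $G(\Lambda)$ is not empty. Given two overtwisted discs in
$M\setminus\Lambda$, shrink $N$ until it misses both. The faces can be pushed off either one of the discs by a smooth
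isotopy rel boundary, and then be made convex. The label of the resulting cutting is the class of that disc. The two
cuttings are related by bypass moves, so by (ii) the discs are equivalent.
\end{proof}

\section{Loose knots and loops of contact structures}
A Legendrian knot is {\em loose\/} if its complement is overtwisted. A {\em formal Legendrian knot\/} is a smooth
embedding of $S^1$, together with a homotopy of its differential, through monomorphisms, to one with values in~$\xi$.
Two Legendrian knots are {\em formally isotopic\/} if they are joined by a path of formal Legendrian knots.

\begin{thm}
\label{thm:loose}
On every closed, connected, oriented $3$-manifold $M$, the following statements hold for all but finitely many isotopy
classes of overtwisted contact structures~$\xi$.
\begin{itemize}
\item[(a)] Two loose Legendrian knots in $(M,\xi)$ are Legendrian isotopic if and only if they are formally isotopic.
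\item[(b)] The homomorphism $\pi_1(\CC,\xi)\to\pi_1(\PP,\xi)$ is an isomorphism.
\end{itemize}
More precisely, they hold whenever all overtwisted discs in $(M,\xi)$ are equivalent, and hence whenever the class of
$\xi$ is not in~$\EE(M)$.
\end{thm}

\begin{proof}
Assume that all overtwisted discs are equivalent. By Proposition~\ref{prop:equiv}, they are contact isotopic.

(a) Let $L_0,L_1$ be formally isotopic, with overtwisted discs $\Delta_i\subset M\setminus L_i$. A contact isotopy
carries $\Delta_1$ to $\Delta_0$, and so moves $L_1$ into $M\setminus\Delta_0$. Formally isotopic Legendrian knots in
the complement of a common overtwisted disc are Legendrian isotopic, see \cite[Section~2.2]{ciel13}
or~\cite{cach20}. The converse is obvious.

(b) Fix an overtwisted disc~$\Delta$. Restriction to $\Delta$ and Eliashberg's theorem give an exact sequence
\[ \pi_2(S^2)\longrightarrow\pi_1(\CC(\Delta))\longrightarrow\pi_1(\PP)\longrightarrow 1.\]
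This proves surjectivity.

An element in the image of $\pi_2(S^2)$ is represented by a loop of plane fields that bounds a disc of plane fields
supported close to~$\Delta$, and hence away from a second overtwisted disc~$\Delta'$. Deform this loop into
$\CC(\Delta\cup\Delta')$. It is contractible in $\PP(\Delta')$, hence in $\CC(\Delta')$, and hence in~$\CC$. For
injectivity it therefore remains to show that $\pi_1(\CC(\Delta))\to\pi_1(\CC)$ is onto.

Write a loop in $\CC$ as $\psi_t^*\xi$ with $\psi_0=\mathrm{id}$. Composing $\psi_t$ on the left with a contact isotopy
does not change the loop. Since $\psi_1(\Delta)$ is contact isotopic to $\Delta$, we may thus assume that
$\psi_1=\mathrm{id}$ near~$\Delta$. By Proposition~\ref{prop:equiv} with $\Delta_0=\Delta_1=\Delta$, we may further assume
that the loop of germs of $\psi_t$ along $\Delta$ is contractible. Then $\psi_t$ is homotopic, rel ends, to an isotopy that
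is the identity near~$\Delta$. This isotopy defines a loop in~$\CC(\Delta)$.
\end{proof}

\begin{rem}
The same argument shows that, for $\xi$ outside $\EE(M)$, the common overtwisted disc can be deleted from the hypotheses of
\cite[Theorem~6]{dige09}. In a homology sphere, for instance, loose knots in these structures are classified by their oriented
knot type, $\tb$ and~$\rot$.
\end{rem}

\section{Exceptions on lens spaces}
In view of Proposition~\ref{prop:ball}, one might expect every exception to Theorem~\ref{thm:loose} to have the form
$\eta\#\xi_{-1}$ with $\eta$ tight. Quotients of Vogel's example show that this is not so.

\begin{thm}
\label{thm:lens}
Every lens space $L(p,q)$ carries an overtwisted contact structure with two loose Legendrian unknots that are formally isotopic,
but not Legendrian isotopic. For $q=1$ and odd $p\geq 3$, the Euler class of this structure is not the Euler class of any tight
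structure. In particular, the structure is then not of the form $\eta\#\xi_{-1}$ with $\eta$ tight.
\end{thm}

\begin{proof}
On $S^3\subset\C^2$ put $s=|z_2|^2$ and $\varphi_j=\arg z_j$, and consider the contact form
\[ \alpha=\cos(3\pi s/2)\,d\varphi_1+\sin(3\pi s/2)\,d\varphi_2 .\]
It defines $\xi_{-1}$, since its angle differs from the angle $-\pi s/2$ of the negative tight structure by one full turn. It is
invariant under the torus action and under the involution $f(z_1,z_2)=(\overline z_2,\overline z_1)$. The disc
$\Delta_0=\{s\leq 2/3,\ \varphi_1=0\}$ is overtwisted. Put $\Delta_1=f(\Delta_0)$.

We first show that $\Delta_0$ and $\Delta_1$ are not equivalent. The Hopf fibre $K=\{s=1/2,\ \varphi_1=\varphi_2\}$ is a
Legendrian unknot with $\tb=1$. The involution $f$ reverses its orientation, so $\rot(K)=0$. This knot is non-loose, cf.\
\cite{dyma04,voge18}: its complement is an $S^1$-invariant structure over a plane with a single dividing line, which is
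tight~\cite{giro01}.

By Eliashberg's theorem, contactomorphisms act transitively on overtwisted discs. Every equivalence class is therefore of the
form $\kappa(\phi(K))$ for a contactomorphism~$\phi$. By (V2), it equals $\kappa(K)$ or $\kappa(-K)$. By (V2) and
Theorem~\ref{thm:loose}(a), there is more than one class. So there are exactly two classes, and $f$ exchanges them. Hence $\Delta_0$
is not equivalent to~$\Delta_1$.

The form $\alpha$ descends to $L(p,q)$, the quotient of $S^3$ by $(z_1,z_2)\mapsto(\omega z_1,\omega^qz_2)$, where
$\omega=e^{2\pi i/p}$. The translates of $\Delta_0$ under this action are disjoint, and so are those of~$\Delta_1$. Thus both discs
project to overtwisted discs. Let $L_0,L_1$ be their boundaries, oriented so that $\rot=-1$. These knots are loose. They are formally
isotopic, since the bundle of contact frames is connected, so that any two overtwisted discs are isotopic as formal contact embeddings.

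A Legendrian isotopy from $L_0$ to $L_1$ would lift to one from $\partial\Delta_0$ to the boundary of a translate of~$\Delta_1$. By
Proposition~\ref{prop:kappa}, the disc $\Delta_0$ would be equivalent to this translate, and hence to~$\Delta_1$. This is a
contradiction.

Finally, let $q=1$, so that the Hopf fibration descends to a circle bundle. The section $s(1-s)\partial_s$ of the contact structure
vanishes, with index one, along the two fibres $s=0$ and $s=1$. The form $\alpha$ orients these fibres in opposite ways, so the Euler
class is zero. The tight structures on $L(p,1)$ have Euler class $j$ times a generator of $H^2(L(p,1))\cong\Z/p$, where
$j\in\{2-p,4-p,\dots,p-2\}$, see~\cite{hond00}. For odd $p$ none of these classes is zero.
\end{proof}

\begin{rem}
Theorem~\ref{thm:loose} does not say which members of $\EE(M)$ are actual exceptions, and the proof of
Proposition~\ref{prop:finite} gives no explicit bound on their number. In particular, we do not know whether $\eta\#\xi_{-1}$ is an
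exception for every tight structure~$\eta$.
\end{rem}

\end{document}
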